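\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.8cm,right=2.8cm,top=3cm,bottom=2.7cm]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
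\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\CH}{\mathrm{CH}}

\title{Gauged maps and the integrality of mirror maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mirror map of a smooth Calabi--Yau zero locus in a GIT quotient of a vector space has integer Taylor coefficients, the Calabi--Yau condition being imposed on the linear data. The gauge group is any reductive group, no prime is excluded, and no mirror family is needed. The proof counts quasimaps in $K$-theory and compares this count, at each root of unity, with the count of cyclic covers. The same method proves the integrality conjectures of Bleau and Sheridan, which cover all Batyrev--Borisov data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper brings together an arithmetic question from mirror symmetry and a method from gauge theory. The question goes back to the computation of Candelas, de la Ossa, Green and Parkes for the quintic threefold \cite{COGP}. Put
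\[
I_0=\sum_{d\ge0}\frac{(5d)!}{d!^5}Q^d,\qquad
I_1=\sum_{d\ge1}\frac{(5d)!}{d!^5}\Big(\sum_{j=d+1}^{5d}\frac5j\Big)Q^d .
\]
The curve counts of the quintic appear after the change of variable
\[
Q\mapsto Q\exp(I_1/I_0)=Q+770\,Q^2+1014275\,Q^3+\cdots,
\]
called the \emph{mirror map}. Both the harmonic sums and the exponential introduce denominators, yet all the coefficients are integers. The expectation that this holds for mirror maps in general is known as the \emph{integrality conjecture}; see Batyrev--van Straten \cite{BvS} and Lian--Yau \cite{LY1}.

Most known cases rest on Dwork's congruences \cite{Dwork}. Lian and Yau \cite{LY2} treated projective hypersurfaces of prime degree. Their result was extended by Zudilin \cite{Zudilin} and by Krattenthaler--Rivoal \cite{KR1,KR2}, and Delaygue \cite{Delaygue} found a criterion for multivariate series of factorial ratios. A second approach uses the $p$-adic cohomology of a mirror family and works at its good primes \cite{KSV,BV}. A third, due to Ganatra, Hanlon, Hicks, Pomerleano and Sheridan \cite{GHHPS}, derives integrality for Greene--Plesser mirrors from homological mirror symmetry. Bleau and Sheridan \cite{BS} formulated precise conjectures that include all Batyrev--Borisov complete intersections.

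Each of these approaches needs a factorial formula or a mirror family. The mirror map itself needs neither. It is defined for any variety $X$ cut out by equivariant equations in a GIT quotient of a vector space, by counting \emph{quasimaps} \cite{CKM,CK}. When the group is non-abelian, no mirror family is known in general.

Quasimaps are the algebraic counterpart of symplectic vortices, which were introduced into Floer theory in \cite{CGS,Woodward}. Our starting point is the way Wu and Xu use them in \cite{WX}. They replace curves in a quotient by vortices upstairs, where no spheres can bubble off, so that all counts are integers. They then show that their closed-open map preserves the identity: they attach a cap to the cylindrical end, deform the domain, and eliminate every non-trivial contribution by a dimension count. We adapt the first step, integrality upstairs, to prove the integrality conjecture for these varieties; our identification of a cap with the unit resembles the second.

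\begin{thm}\label{t:main}
Let $X$ be a smooth connected zero locus in a GIT quotient of a vector space by a reductive group, with a Calabi--Yau or, more generally, semi-positive presentation (conditions {\bf(H1)}--{\bf(H3)} of Section \ref{s:quasimaps}). Let $I_0$ and $I_1$ be the scalar and the divisor components of its $I$-function, as in \eqref{e:I}. Then $I_0\in\Z[[Q]]$, and
\[
\exp\big(\langle I_1,\gamma\rangle/I_0\big)\in\Z[[Q]]\qquad\text{for every }\gamma\in H_2(X;\Z).
\]
Thus the mirror map $Q^\gamma\mapsto Q^\gamma\exp(\langle I_1,\gamma\rangle/I_0)$ has integer coefficients.
\end{thm}

There is no restriction on the dimension or the Picard number, and $X$ need not be compact. To our knowledge, the statement was open in this generality even after inverting finitely many primes. A concrete case is the following.

\begin{cor}\label{c:zero}
Let $Y=V^{ss}/G$ be a Grassmannian, a flag variety of type $A$, or a quiver flag variety, with its standard presentation. Let $X\subset Y$ be the zero locus of a transverse section of the bundle associated with a representation $E$, where $\det E=\det V$, and assume that $X$ is connected. Write $I_1/I_0=\sum\tau_ip_i$ in a basis $(p_i)$ of $H^2(X;\Z)/\mathrm{torsion}$. Then every $\exp(\tau_i)$ has integer coefficients.
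\end{cor}

Here is the idea of the proof. Quasimaps from a fixed $\PP^1$ have no bubbles and no automorphisms. Their count in $K$-theory is a rational function of the rotation parameter $q$ with integer coefficients, and the Riemann--Roch formula computes it with no orbifold corrections. Its expansion at a root of unity of order $k$ is governed by the quasimaps that are invariant under the cyclic group $\mu_k$. We regard these as caps with a cylindrical end at $\infty$. Once breaking along that end is allowed, a dimension count shows that the leading contribution of the caps is a multiple of the unit. The same holds for the caps that are $k$-fold covers. Comparing the two gives all the residues of a $q$-analogue of $I_1/I_0$, and these residues force integrality.

For toric complete intersections the comparison can be made term by term, with no smoothness assumption. This yields the integrality assertions conjectured in \cite{BS}; the precise statement is Theorem \ref{t:toric}.

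\begin{thm}\label{t:BS}
Consider complete intersection data whose Minkowski sum polytope has the origin as its only interior lattice point. Then the associated naive and true mirror maps have integer coefficients.
\end{thm}

Many cases of Theorem \ref{t:BS}, especially for the naive maps, are contained in the works cited above. We do not address the positivity conjecture of \cite{BS}.

\begin{rem}
Several ingredients have predecessors. Jockers and Mayr \cite{JM} related the integrality of mirror maps to the $K$-theoretic count on physical grounds. Poles at roots of unity in quantum $K$-theory were described by Givental--Tonita \cite{GT} and Givental \cite{Givental}. Our Proposition \ref{p:roots} is what their description, combined with the wall-crossing of \cite{ZZ}, suggests at leading order; we prove it directly. The factorization in Section \ref{s:invariant} is a $\mu_k$-invariant form of the graph space argument of \cite{CK} and of Okounkov's capping operator \cite{Okounkov}. Quasimap counts at roots of unity were studied for quiver varieties in \cite{KoS,BL}. Lemma \ref{l:criterion} is close to the admissible series of \cite{KS} and the $q$-Gauss congruences of \cite{Gorodetsky}, and the toric computation is a variant of the $q$-Lucas theorem (compare \cite{ABDJ,GZ}). From \cite{WX} we take the idea of counting upstairs but no theorem, and unlike \cite{WX} we use virtual classes.
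\end{rem}

\section{Quasimaps and mirror maps}\label{s:quasimaps}

This section fixes the setting and recalls the definition of the mirror map. The foundational results that we use are collected in Appendix \ref{s:appendix}. We work over $\CC$ with the following notation.

\begin{itemize}
\item $G$ is a reductive group, $\theta$ is a character of $G$, $V$ and $E$ are representations, and $s:V\to E$ is an equivariant polynomial map. Let $W=s^{-1}(0)$ as a scheme, and put
\[
\fX=[W/G],\qquad X=[W^{ss}/G],\qquad W^{ss}=W\cap V^{ss}(\theta).
\]
We write $\TT=[\mathfrak g\to V\xrightarrow{ds}E]$ for the complex of vector bundles on $\fX$ placed in degrees $-1,0,1$.

\item A \emph{quasimap} from a pointed nodal curve $C$ is a morphism $u:C\to\fX$ such that $u^{-1}(X)$ is dense and contains the nodes and the marked points. Its \emph{class} $\beta$ sends a character of $G$ to the degree of the associated line bundle on $C$. We put
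\[
|\beta|=\beta(\theta),\qquad c_1(\beta)=\deg u^*\TT=\beta(\det V)-\beta(\det E).
\]

\item The following hypotheses are in force throughout.

{\bf(H1)} Every $\theta$-semistable point of $V$ is stable.

{\bf(H2)} The map $s$ is a submersion along $W^{ss}$, the group $G$ acts freely on $W^{ss}$, and $X$ is non-empty and connected.

{\bf(H3)} $c_1(\beta)\ge0$ for the class $\beta$ of every quasimap from $\PP^1$.

\noindent So $X$ is a smooth quasi-projective variety, say of dimension $n$, and $\TT|_X\simeq TX$. The \emph{Calabi--Yau condition} $\det V=\det E$ implies {\bf(H3)}.

\item $\Gamma$ is the monoid generated by the classes of quasimaps from $\PP^1$ with $c_1=0$. The degree $|\cdot|$ is positive on $\Gamma\setminus0$ and has finite fibres (Lemma \ref{l:finite}). For a ring $R$, we write $R[[Q]]$ for the ring of series $\sum_{\beta\in\Gamma}a_\beta Q^\beta$. The notation $f(Q^k)$ refers to the substitution $Q^\beta\mapsto Q^{k\beta}$.

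\item $\CC^*$ acts on $\PP^1$ by rotation. Its character on $T_0\PP^1$ is $q$, and $z=c_1(q)$.

\item $\CH^*(X)$ is the Chow ring with complex coefficients. We give $\CH^i(X)z^j$ the \emph{degree} $i+j$.
\end{itemize}

\subsection{The moduli spaces}

An \emph{expansion} is a chain of projective lines $C=C_0\cup\dots\cup C_m$, with $C_0=\PP^1$ and $C_1$ attached at $\infty$, together with a smooth marked point $x\in C_m$. When $m=0$ we take $x=\infty$. Isomorphisms are the identity on $C_0$. Expansions form a smooth Artin stack $\cT$ of dimension zero \cite{Li,GV}. We call $C_1\cup\dots\cup C_m$ the \emph{tail}. Chains with one marked point on each end, and with no parametrized component, form a smooth stack $\cT^\sim$ of dimension $-1$.

For $\beta\in\Gamma$ we use four moduli spaces.
\begin{enumerate}
\item $\ov M_\beta$ parametrizes quasimaps of class $\beta$ from expansions, of positive degree on each component of the tail. Let $\ev:\ov M_\beta\to X$ be the evaluation at $x$.
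\item $M_\beta\subset\ov M_\beta$ is the open locus where $C=\PP^1$.
\item $F_\beta\subset M_\beta$ is the $\CC^*$-fixed locus.
\item $M_\beta^\sim$, for $\beta\ne0$, parametrizes quasimaps of class $\beta$ from two-pointed chains, of positive degree on each component. It has evaluations $\ev_1,\ev_2:M^\sim_\beta\to X$.
\end{enumerate}
The stacks $\ov M_\beta$ and $M^\sim_\beta$ are Deligne--Mumford, and their evaluation maps are proper. If $\pi$ denotes the universal curve, the dual of
\[
\EE=R\pi_*u^*\TT
\]
is a perfect obstruction theory relative to $\cT$, respectively $\cT^\sim$. The rank of $\EE$ is $n+c_1(\beta)=n$. By {\bf(H3)}, the class of each irreducible component of such a quasimap has $c_1=0$, and so lies in $\Gamma$.

A quasimap from a \emph{fixed} curve has no automorphisms, because an automorphism is trivial over the dense set $u^{-1}(X)$. Hence $\ov M_\beta\to\cT$ and $M_\beta^\sim\to\cT^\sim$ are representable, and $M_\beta$ is an algebraic space. The fixed locus $F_\beta$ is a scheme, projective over $X$ (Lemma \ref{l:projective}).

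\subsection{The $I$-function}

The fixed part of $\EE|_{F_\beta}$ is the virtual tangent bundle of $F_\beta$. Its moving part is the virtual normal bundle $N$. Following \cite{CKM,CK}, set
\begin{equation}\label{e:I}
I(Q,z)=\sum_{\beta\in\Gamma}Q^\beta\,\ev_*\frac{[F_\beta]^{\vir}}{e(N)}
=I_0(Q)+\frac{I_1(Q)}z+\frac{I_2(Q)}{z^2}+\cdots .
\end{equation}
Since $\EE$ has rank $n$, each term has degree zero. So $I_j$ takes values in the rational Chow group of codimension $j$. The term $\beta=0$ equals $1$.

In the Calabi--Yau case \eqref{e:I} is the whole small $I$-function. In the semi-positive case we have omitted the classes with $c_1>0$, which affect neither $I_0$ nor the divisor part of the coefficient of $z^{-1}$. The mirror theorems \cite{CK,Zhou} explain the role of $I_1/I_0$ in Gromov--Witten theory, but we will not need them.

\section{The $K$-theoretic count}\label{s:K}

\subsection{An abstract integrality criterion}

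Let
\[
\Lambda=\Z[q,q^{-1}]\big[(1-q^m)^{-1}:m\ge1\big].
\]
Since the denominators are monic up to sign, an element of $\Lambda$ with no pole at any root of unity lies in $\Z[q,q^{-1}]$.

In this subsection $\Gamma$ may be any submonoid of a lattice with an additive degree $\Gamma\to\Z_{\ge0}$ that is positive on $\Gamma\setminus0$ and has finite fibres. Expansions in $z$ are taken for each coefficient of $Q$ separately.

\begin{lemma}\label{l:criterion}
Let $f_0,f_1\in\QQ[[Q]]$ have constant terms $1$ and $0$, and let $A,B\in\Lambda[[Q]]$ have constant terms $1$ and $0$. Suppose that for each root of unity $\zeta$, of order $k\ge1$, there is $P_\zeta\in\CC[[Q]]$ with
\begin{equation}\label{e:criterion}
\begin{split}
A(Q,\zeta e^z)&=P_\zeta(Q)f_0(Q^k)+O(z),\\
B(Q,\zeta e^z)&=P_\zeta(Q)\frac{f_1(Q^k)}{kz}+O(1).
\end{split}
\end{equation}
Then $\exp(f_1/f_0)\in\Z[[Q]]$.
\end{lemma}

\begin{proof}
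Put $\tau=f_1/f_0$ and $h=B/A=\sum h_\beta Q^\beta\in\Lambda[[Q]]$. The series $P_\zeta$ has constant term $1$, so it cancels from the quotient:
\[
h(Q,\zeta e^z)=\frac{\tau(Q^k)}{kz}+O(1).
\]
There are unique rational numbers $\nu_\beta$ with $\tau=\sum_{\beta\ne0}\nu_\beta\sum_{j\ge1}Q^{j\beta}/j$. Then $\exp\tau=\prod(1-Q^\beta)^{-\nu_\beta}$, so it suffices to show that $\nu_\beta\in\Z$. Consider
\[
g=\sum_{\beta\ne0}\nu_\beta\sum_{j\ge1}\frac{Q^{j\beta}}{q^j-1}.
\]
At $q=\zeta e^z$ only the terms with $k\mid j$ are singular, and their polar parts add up to $\tau(Q^k)/(kz)$. Thus $h-g$ has no pole at any root of unity.

We argue by induction on the degree of $\beta$. By the inductive hypothesis,
\[
h'=h_\beta-\sum_{j\ge2,\ \beta/j\in\Gamma}\frac{\nu_{\beta/j}}{q^j-1}
\]
lies in $\Lambda$. Moreover $h'-\nu_\beta/(q-1)$ has no pole at any root of unity. Therefore $(q-1)h'\in\Z[q,q^{-1}]$, and its value at $q=1$ is $\nu_\beta$.
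\end{proof}

\subsection{The $K$-theoretic $I$-function}

The virtual normal bundle of $F_\beta$ has the form $N=\sum_{w\ne0}N_wq^w$, where each $N_w$ is a difference of vector bundles. For a vector bundle $L$ of rank $r$, the class $\lambda_{-1}(L^\vee q^{-w})$ is $(1-q^{-w})^r$ plus a nilpotent element. So $\lambda_{-1}(N^\vee)$ is defined and invertible in $K^0(F_\beta)\otimes\Lambda$.

\begin{defn}
The $K$-theoretic $I$-function is
\[
\cI(Q,q)=\sum_{\beta\in\Gamma}Q^\beta\,\ev_*\frac{\cO^{\vir}_{F_\beta}}{\lambda_{-1}(N^\vee)}\ \in\ \big(K(X)\otimes_\Z\Lambda\big)[[Q]].
\]
\end{defn}

Here $K(X)$ is the Grothendieck group with integer coefficients. Applying the Chern character and expanding at $q=\zeta e^z$, we obtain
\[
\ch\cI(Q,\zeta e^z)\in\CH^*(X)((z))[[Q]].
\]
The next proposition contains all that we need about these expansions. It is proved in Section \ref{s:invariant}.

\begin{prop}\label{p:roots}
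Let $\zeta$ be a root of unity of order $k$.
\begin{enumerate}
\item {\bf(Regularity)} The series $\ch\cI(Q,\zeta e^z)$ has no terms of negative degree.
\item {\bf(Factorization)} Its part of degree zero is $P_\zeta(Q)\,I(Q^k,kz)$ for some scalar series $P_\zeta\in\CC[[Q]]$.
\item {\bf(Normalization)} $P_1=1$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
The rank and $\langle c_1(\cdot),\gamma\rangle$ are homomorphisms $K(X)\to\Z$. Let $A,B\in\Lambda[[Q]]$ be the images of $\cI$ under them. Their constant terms are $1$ and $0$. Taking the components in $\CH^0(X)$ and $\CH^1(X)$ in Proposition \ref{p:roots}, we get \eqref{e:criterion} with $f_0=I_0$ and $f_1=\langle I_1,\gamma\rangle$. Lemma \ref{l:criterion} gives the integrality of $\exp(f_1/f_0)$.

By \eqref{e:criterion}, the coefficients of $A$ have no poles at roots of unity, so they lie in $\Z[q,q^{-1}]$. Since $P_1=1$, we have $I_0=A(Q,1)\in\Z[[Q]]$.
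\end{proof}

\section{Invariant quasimaps}\label{s:invariant}

Fix $\zeta$ of order $k$, and let $\mu_k\subset\CC^*$ be the group it generates. We compactify the space of $\mu_k$-invariant quasimaps and apply localization to it twice.

\subsection{Rotating the expansions}

The stack $\cT$ has smooth charts $\mathbb A^m$. The universal curve $\PP^1[m]$ over $\mathbb A^m$ is the blow-up of $\PP^1[m-1]\times\mathbb A^1$ along the product of the marked section with $\{0\}$, starting from $\PP^1[0]=\PP^1$ \cite{Li}. By induction the centres are invariant under rotation, so the rotation of $\PP^1$ lifts to $\PP^1[m]$, acting trivially on $\mathbb A^m$. The lift is unique, because blow-ups are birational. The lifts therefore glue to a fibrewise $\CC^*$-action on the universal curve over $\cT$.

Near a node $ab=t$ this action is $(a,b)\mapsto(\lambda a,\lambda^{-1}b)$. So it rotates every component of every expansion faithfully, fixing $0$, the nodes and $x$. Restricting it to tails gives a fibrewise action over $\cT^\sim$.

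In this way $\CC^*$ acts on $\ov M_\beta$ over $\cT$, and on $M_\beta^\sim$ over $\cT^\sim$. On $\ov M_\beta$ this action is isomorphic to the usual one, which changes the parametrization of $C_0$. The maps to $\cT$ and $\cT^\sim$ are representable. They are also separated, because their sources are separated and their targets have separated diagonal. Hence the fibrewise fixed loci of $\mu_k$ are closed substacks
\[
Z_\beta\subset\ov M_\beta,\qquad Z^\sim_\beta\subset M^\sim_\beta .
\]
In particular their evaluation maps are proper.

Since quasimaps from a fixed curve have no automorphisms, an invariant quasimap descends uniquely to a morphism $[C/\mu_k]\to\fX$. Over $Z_\beta$ and $Z_\beta^\sim$ we have
\[
\EE=\bigoplus_{j\in\Z/k}\EE_j,
\]
where $\mu_k$ acts on $\EE_j$ through $q^j$. The summand $\EE_0$ is the cohomology of $\TT$ on $[C/\mu_k]$, so its dual is a perfect obstruction theory relative to $\cT$, respectively $\cT^\sim$.

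At a fixed point of the rotation, $\mu_k$ acts on the fibre of the principal $G$-bundle. This action is trivial if the point maps to $X$, by {\bf(H2)}. So it can be non-trivial only at $0\in C_0$. Let
\[
Z'_\beta\subset Z_\beta
\]
be the locus where it is trivial at $0$ as well. This locus is open and closed, because the weight spaces of $\mu_k$ in the bundle associated with a faithful representation of $G$ have locally constant rank.

On $Z^\sim_\beta$, with first marked point $x_1$, put
\[
\EE^\sim=R\pi_*\big(u^*\TT(-x_1)\big)=\bigoplus_{j\in\Z/k}\EE^\sim_j .
\]

\begin{lemma}\label{l:rank}
Every $\EE_j^\sim$ has rank zero, and $Z^\sim_\beta$ has virtual dimension $n-1$.
\end{lemma}

\begin{proof}
Consider a point of $Z_\beta^\sim$. For each component $C_i$ of the chain, let $y_i$ be its special point nearest to $x_1$. As a virtual representation of $\mu_k$, the fibre of $\EE^\sim$ is $\sum_i\chi(C_i,u^*\TT(-y_i))$.

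Both fixed points of $C_i$ map to $X$. Hence $u|_{C_i}=\bar u\circ p$, where $p:C_i\to\PP^1$ is the quotient by $\mu_k$. The bundle $p_*\cO(-y_i)$ is the sum of $k$ isotypic line bundles. It has no cohomology, so each of them is $\cO(-1)$. Each isotypic part of $\chi(C_i,u^*\TT(-y_i))$ therefore has rank
\[
\chi\big(\PP^1,\bar u^*\TT(-1)\big)=\deg\bar u^*\TT=\tfrac1k\deg u^*\TT|_{C_i}=0 .
\]
Finally, $\EE_0=\EE^\sim_0+\ev_1^*TX$ has rank $n$, and $\dim\cT^\sim=-1$.
\end{proof}

\subsection{Two series of caps}

For an equivariant virtual bundle $\mathbb F=\bigoplus_{j\in\Z/k}\mathbb F_j$, define the multiplicative class
\[
\Psi(\mathbb F)=\td(\mathbb F_0)\prod_{j\ne0}\ \prod_{y}\frac1{1-\zeta^{-j}e^{-y}},
\]
where $y$ runs over the $\CC^*$-equivariant Chern roots of $\mathbb F_j$. Since $\zeta^{-j}\ne1$ for $j\ne0$, this is an invertible power series in equivariant Chern classes. Its definition does not require inverting $z$.

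Note that $F_\beta\subset Z_\beta$. Let $N^{(k)}=\sum_{k\mid w}N_wq^w$ be the moving part of $\EE_0|_{F_\beta}$, and let $F'_\beta=F_\beta\cap Z'_\beta$. Put
\[
I^\Psi=\sum_\beta Q^\beta\,\ev_*\frac{\Psi(\EE)\cap[F_\beta]^{\vir}}{e(N^{(k)})},\qquad
I'=\sum_\beta Q^\beta\,\ev_*\frac{[F'_\beta]^{\vir}}{e(N^{(k)})}.
\]

\begin{lemma}\label{l:caps}
We have $I^\Psi=\td(X)\,\ch\cI(Q,\zeta e^z)$ and $I'=I(Q^k,kz)$.
\end{lemma}

\begin{proof}
Apply the virtual Riemann--Roch formula \eqref{e:RR} to $\ev:F_\beta\to X$, and substitute $q=\zeta e^z$. A Chern root $\xi$ of $N_w$ contributes $(1-\zeta^{-w}e^{-y})^{-1}$, where $y=\xi+wz$. If $k\nmid w$, this is the corresponding factor of $\Psi(\EE)$. If $k\mid w$, it is the Todd factor of $y$ divided by $y$. The remaining factor of $\td(\EE_0)$ is the Todd class of the virtual tangent bundle of $F_\beta$, which appears in \eqref{e:RR}. This proves the first identity.

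An invariant quasimap from $\PP^1$ with trivial action at $0$ and $\infty$ descends uniquely along the quotient $p:\PP^1\to\PP^1$, and the same is true in families. So pull-back by $p$ is an isomorphism
\[
M_{\beta}\simeq Z'_{k\beta}\cap M_{k\beta},
\]
and $Z'_\beta\cap M_\beta$ is empty when $\beta\notin k\Gamma$. The obstruction theories agree because $(p_*\cO)^{\mu_k}=\cO$. Rotation by $\lambda$ on the right corresponds to rotation by $\lambda^k$ on the left. Thus $Q^\beta$ is replaced by $Q^{k\beta}$, and $z$ by $kz$.
\end{proof}

\subsection{Breaking at the cylindrical end}

Let $\psi$ be the cotangent line class at $x_1$ on $Z^\sim_\beta$. Define an operator on $\CH^*(X)((z))[[Q]]$, linear in $z$ and $Q$, by
\begin{equation}\label{e:U}
U(a)=a+\sum_{\beta\ne0}Q^\beta\,\ev_{2*}\Big(\frac{\ev_1^*a\cdot\Psi(\EE^\sim)}{-z-\psi}\cap[Z_\beta^\sim]^{\vir}\Big),
\end{equation}
where $\Psi(\EE^\sim)$ is formed with non-equivariant Chern classes. Let $U^0$ be given by the same formula without the factor $\Psi(\EE^\sim)$.

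By Lemma \ref{l:rank}, the operator $U^0$ preserves degrees, and $\Psi(\EE^\sim)$ has constant term $1$. So $U-U^0$ strictly raises degrees. Both $U$ and $U^0$ are the identity at $Q=0$, hence invertible. It follows that
\begin{equation}\label{e:inverse}
(U^0)^{-1}\text{ preserves degrees, and }U^{-1}-(U^0)^{-1}\text{ strictly raises them.}
\end{equation}

\begin{lemma}\label{l:factor}
The equivariant push-forwards to $X$ satisfy
\[
\sum_\beta Q^\beta\,\ev_*\big(\Psi(\EE)\cap[Z_\beta]^{\vir}\big)=U(I^\Psi),\qquad
\sum_\beta Q^\beta\,\ev_*[Z'_\beta]^{\vir}=U^0(I').
\]
\end{lemma}

\begin{proof}
We apply the virtual localization formula \eqref{e:loc} to $Z_\beta$. The $\CC^*$-fixed locus of $\ov M_\beta$ is the usual one for a graph space \cite[Section 4.1]{CK}. It is the disjoint union of $F_\beta$ and of the stacks $F_{\beta_1}\times_XM^\sim_{\beta_2}$, where $\beta=\beta_1+\beta_2$ and $\beta_2\ne0$. A quasimap is $\mu_k$-invariant exactly when its restrictions to $C_0$ and to the tail are. Hence
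\[
Z_\beta^{\CC^*}=F_\beta\ \sqcup\bigsqcup_{\beta_1+\beta_2=\beta,\ \beta_2\ne0}F_{\beta_1}\times_XZ^\sim_{\beta_2}.
\]
The loci $F_\beta$ contribute $I^\Psi$.

Consider $F_{\beta_1}\times_XZ^\sim_{\beta_2}$. The rotation of the tail is an automorphism of the expansion. After undoing it, $\CC^*$ acts only on $C_0$. The exact sequence
\[
0\to\cO_{\mathrm{tail}}(-x_1)\to\cO_C\to\cO_{C_0}\to0
\]
is compatible with this action and with the action of $\mu_k$. Tensoring it with $u^*\TT$ gives
\[
\EE_j=\EE_j|_{F_{\beta_1}}+\EE_j^\sim\qquad(j\in\Z/k),
\]
where $\CC^*$ acts trivially on the second summand. So $\Psi(\EE)$ restricts to $\Psi(\EE|_{F_{\beta_1}})\Psi(\EE^\sim)$.

Among the deformations and automorphisms of the curve, only the smoothing of the node at $\infty\in C_0$ has non-zero weight. Its Euler class is $-z-\psi$. The Euler class of the virtual normal bundle is therefore
\[
e(N^{(k)})\,(-z-\psi).
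\]
By the normalization sequence at that node, the fixed part of the obstruction theory is that of the fibre product over the smooth variety $X$. Its virtual class is $\Delta^!([F_{\beta_1}]^{\vir}\times[Z^\sim_{\beta_2}]^{\vir})$, where $\Delta$ is the diagonal of $X$.

Since $\Delta^!$ commutes with proper push-forward, this locus contributes the $\beta_2$-term of \eqref{e:U} applied to the $\beta_1$-term of $I^\Psi$. Summing proves the first identity.

The condition defining $Z'_\beta$ concerns only the point $0\in C_0$. So the same computation, with $F'$ in place of $F$ and $1$ in place of $\Psi$, proves the second identity.
\end{proof}

\subsection{Proof of Proposition \ref{p:roots}}

The left-hand sides in Lemma \ref{l:factor} are proper push-forwards of non-localized equivariant classes. They therefore lie in $\CH^*(X)[[z]][[Q]]$. An element of this ring has no terms of negative degree. As $X$ is connected, its part of degree zero is a scalar multiple of the unit.

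Let $c(Q)\cdot1$ be the part of degree zero of $U(I^\Psi)$. By \eqref{e:inverse}, the series $I^\Psi$ has no terms of negative degree, and its part of degree zero is
\[
c(Q)\,(U^0)^{-1}(1).
\]
On the other hand, $I'=I(Q^k,kz)$ is homogeneous of degree zero, and hence so is $U^0(I')$. Thus $U^0(I')=c'(Q)\cdot1$ for a scalar series $c'$ with constant term $1$. This means that
\[
(U^0)^{-1}(1)=c'(Q)^{-1}I(Q^k,kz).
\]
Multiplication by $\td(X)^{-1}$ changes $I^\Psi$ only in positive degrees. By Lemma \ref{l:caps}, assertions (1) and (2) hold with $P_\zeta=c/c'$.

For $k=1$ we have $N^{(k)}=N$, and $\Psi(\EE)=\td(\EE)$ has constant term $1$. So the part of degree zero of $I^\Psi$ is $I$, which proves (3). \qed

\section{Applications}\label{s:applications}

\subsection{Zero loci in non-abelian quotients}

\begin{proof}[Proof of Corollary \ref{c:zero}]
In these presentations $G$ acts freely on $V^{ss}$, and $V\setminus V^{ss}$ has codimension at least two. The given section is an equivariant map $V^{ss}\to E$, so it extends to a polynomial map $s:V\to E$. Then {\bf(H1)}--{\bf(H3)} hold. Apply Theorem \ref{t:main} to classes $\gamma_i$ with $\langle p_j,\gamma_i\rangle=\delta_{ij}$.
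\end{proof}

The scheme $s^{-1}(0)$ may have excess dimension along the unstable locus. This is why we did not assume it to be a complete intersection.

\begin{example}
Let $X\subset\mathrm{Gr}(r,m)$ be a smooth complete intersection of dimension at least three and of degrees $l_1,\dots,l_c$, with $\sum l_a=m$. Let $x_1,\dots,x_r$ be the Chern roots of the dual tautological bundle, and let $H=\sum x_i$. By \cite{BCK} (see also \cite{Webb}), twisted by the defining equations,
\[
I=\sum_{d\in\Z_{\ge0}^r}\big((-1)^{r-1}Q\big)^{|d|}
\prod_{i<j}\frac{x_i-x_j+(d_i-d_j)z}{x_i-x_j}\cdot
\frac{\prod_a\prod_{t=1}^{l_a|d|}(l_aH+tz)}{\prod_i\prod_{t=1}^{d_i}(x_i+tz)^m},
\]
where $|d|=\sum d_i$. By the Lefschetz theorem $H$ generates $H^2(X;\Z)$. So if $I_1/I_0=\tau H$, then $Q\exp\tau$ and its compositional inverse have integer coefficients. For seven hyperplane sections of $\mathrm{Gr}(2,7)$, for instance, $I_0=1+5Q+\cdots$ and $Q\exp\tau=Q+14Q^2+\cdots$.
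\end{example}

\subsection{Toric complete intersections}

Let $J=J_1\sqcup\dots\sqcup J_p$ be a finite set, and let $v_b\in\Z^d$ for $b\in J$. Put
\[
\Delta_i=\operatorname{conv}\big(\{0\}\cup\{v_b:b\in J_i\}\big),\qquad\Delta=\Delta_1+\dots+\Delta_p .
\]
We assume:

\smallskip
{\bf(H4)} The origin lies in the interior of $\Delta$, and it is the only lattice point there.
\smallskip

\noindent This holds for Batyrev--Borisov data, where $\Delta$ is reflexive.

Let $\mathbb L=\{m\in\Z^J:\sum m_bv_b=0\}$, and write $m(i)=\sum_{b\in J_i}m_b$. Fix $a\in J$, and number the parts so that $a\in J_1$. Consider the monoids
\[
\Gamma_+=\mathbb L\cap\Z^J_{\ge0},\qquad
\Gamma_a=\{m\in\mathbb L:\ m(1)\ge0,\ m_b\ge0\text{ for }b\ne a\},
\]
with degree $m(1)+\sum_{b\ne a}m_b$. For $m\in\Gamma_a$ define the polynomial
\[
c_m(x)=\prod_{j=m_a+1}^{m(1)}(x+j)\cdot\frac{\prod_{i\ge2}m(i)!}{\prod_{b\ne a}m_b!}.
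\]
For $m\in\Gamma_+$, the number $c_m(0)$ is a product of multinomial coefficients, and $c_m'(0)=c_m(0)\sum_{j=m_a+1}^{m(1)}1/j$. For $m_a<0$ we have
\[
c_m(0)=0,\qquad c'_m(0)=(-1)^{m_a+1}(-m_a-1)!\,\frac{\prod_im(i)!}{\prod_{b\ne a}m_b!}.
\]
For $\Gamma=\Gamma_+$ or $\Gamma=\Gamma_a$, put
\[
f_0=\sum_{m\in\Gamma}c_m(0)Q^m,\qquad f_1=\sum_{m\in\Gamma}c_m'(0)Q^m .
\]
In the terminology of \cite{BS}, the series $\exp(f_1/f_0)$ is the $a$-th component of the \emph{naive} mirror map when $\Gamma=\Gamma_+$, and of the \emph{true} mirror map when $\Gamma=\Gamma_a$. The following is the precise form of Theorem \ref{t:BS}.

\begin{thm}\label{t:toric}
Under {\bf(H4)}, we have $\exp(f_1/f_0)\in\Z[[Q]]$ for both choices of $\Gamma$.
\end{thm}

\begin{proof}
Write $(q)_l=\prod_{j=1}^l(1-q^j)$. In place of the $K$-theoretic count we use
\[
\mathfrak c_m(q,y)=\prod_{j=m_a+1}^{m(1)}(1-e^yq^j)\cdot\frac{\prod_{i\ge2}(q)_{m(i)}}{\prod_{b\ne a}(q)_{m_b}}.
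\]
The series $A=\sum_{m\in\Gamma}\mathfrak c_m(q,0)Q^m$ and $B=\sum_{m\in\Gamma}\partial_y\mathfrak c_m(q,0)Q^m$ lie in $\Lambda[[Q]]$ and have constant terms $1$ and $0$. By Lemma \ref{l:criterion} it suffices to check \eqref{e:criterion}.

Let $\zeta$ have order $k$, put $q=\zeta e^z$, and give $y$ and $z$ degree one. Write $m=k\bar m+r$, where $\bar m\in\Z^J$ and $0\le r_b<k$. A factor of $\mathfrak c_m$ with $k\nmid j$ is a unit with constant term $1-\zeta^j$. A factor with $k\mid j$ is $-(y+jz)$ or $-jz$, times a unit with constant term $1$. The lowest degree occurring in $\mathfrak c_m$ is therefore
\[
\sum_i\lfloor m(i)/k\rfloor-\sum_b\bar m_b=\sum_i\lfloor r(i)/k\rfloor\ \ge0 .
\]
If this number is positive, the term contributes $O(z)$ to $A$ and $O(1)$ to $B$.

Otherwise $r(i)\le k-1$ for all $i$. Then the lattice point
\[
-\sum_b\bar m_bv_b=\sum_b\frac{r_b}k\,v_b
\]
lies in $(1-\frac1k)\Delta$, hence in the interior of $\Delta$. By {\bf(H4)} it is zero, so $r\in\Gamma_+$ and $\bar m\in\mathbb L$. Since $\bar m_b=\lfloor m_b/k\rfloor$ and $\bar m(1)=\lfloor m(1)/k\rfloor$, we have $\bar m\in\Gamma$. Conversely, every $\bar m\in\Gamma$ and every $r\in\Gamma_+$ with all $r(i)<k$ arise in this way from $m=k\bar m+r\in\Gamma$.

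For such $m$, the factors with $k\mid j$ contribute $c_{\bar m}(y/(kz))$ to the part of degree zero. Among the other factors, the complete periods $\prod_{j=1}^{k-1}(1-\zeta^j)$ occur equally often in the numerator and the denominator. What remains is $\mathfrak c_r(\zeta,0)$. So the part of degree zero of $\mathfrak c_m$ is $\mathfrak c_r(\zeta,0)\,c_{\bar m}(y/(kz))$. Taking the coefficients of $y^0$ and $y^1$, we obtain \eqref{e:criterion} with
\[
P_\zeta(Q)=\sum_{r\in\Gamma_+,\ r(i)<k\text{ for all }i}\mathfrak c_r(\zeta,0)\,Q^r.\qedhere
\]
\end{proof}

\appendix

\section{Foundations of the quasimap count}\label{s:appendix}

We state the results from the literature on which the proof depends, and check that they apply under {\bf(H1)} and {\bf(H2)}.

\subsection{Properness and obstruction theories}

Under {\bf(H1)}, the moduli stacks of $(0+)$-stable quasimaps to $[V^{ss}/G]$ of fixed genus, class and number of markings are Deligne--Mumford and proper over $\operatorname{Spec}\CC[V]^G$. The same holds for the graph spaces, in which one component is parametrized by $\PP^1$. See \cite[Theorems 7.1.6 and 7.2.2]{CKM}, and \cite[Theorem 2.7]{CCK} for finite stabilizers.

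Factoring through $\fX$ is a closed condition. By {\bf(H2)}, the domain of such a quasimap has no orbifold points. The stack $M^\sim_\beta$ is the resulting two-pointed moduli stack of genus zero. The stack $\ov M_\beta$ is the closed locus in the one-pointed graph space where the marking lies over $\infty$. Hence their evaluation maps to $X$ are proper. The locus $F_\beta$ is open and closed in $\ov M_\beta^{\,\CC^*}$ \cite[Section 4.1]{CK}, so it is proper over $X$ as well.

These stacks are truncations of open parts of derived mapping stacks, whose target is the quotient by $G$ of the derived zero locus of $s$. The tangent complex of this target is $\TT$. So $\EE^\vee$ is a relative obstruction theory \cite[Section 1]{STV}, compatible with gluing at nodes. The same applies to maps from $[C/\mu_k]$. When $W$ has the expected dimension, this is the obstruction theory of \cite{CKM}.

On each curve, $u^*\TT$ has no cohomology sheaf in degree $-1$, and its cohomology sheaf in degree $1$ has finite support. Its hypercohomology thus lies in degrees $0$ and $1$, so the obstruction theory is perfect. It has an equivariant global resolution, because $\TT$ is a complex of vector bundles and the universal curve is projective.

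\begin{lemma}\label{l:finite}
A non-zero class of a quasimap from $\PP^1$ has positive degree, and only finitely many such classes have a given degree.
\end{lemma}

\begin{proof}
This is the argument of \cite[Section 3.2]{CKM}. By Grothendieck's theorem, the principal bundle is induced from a cocharacter $d$ of a maximal torus. Let $S$ be the set of weights $\rho$ of $V$ for which the corresponding component of the section is non-zero. Then $\rho(d)\ge0$ for $\rho\in S$. The generic value of the section is stable. By the Hilbert--Mumford criterion, $\theta$ is therefore positive away from the origin on the rational polyhedral cone $\{\rho\ge0\text{ for }\rho\in S\}$. There are finitely many sets $S$, and each such cone contains finitely many lattice points with a given value of $\theta$.
\end{proof}

\begin{lemma}\label{l:projective}
$F_\beta$ is a scheme, projective over $X$.
\end{lemma}

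\begin{proof}
An explicit description is given in \cite[Section 4]{Webb}; the following suffices here. Choose a closed embedding $G\subset\mathrm{GL}(L)$, and let $L_X$ be the associated bundle on $X$. A fixed quasimap is constant on $\PP^1\setminus\{0\}$. Its associated vector bundle is a $\CC^*$-equivariant extension of $\ev^*L_X$ across $0$. Such an extension amounts to a $\Z$-filtration of $\ev^*L_X$ by subbundles.

This gives a morphism from each connected component of $F_\beta$ to a flag bundle of $L_X$. It is injective on closed points: a $G$-valued map on a punctured disc that extends as a $\mathrm{GL}(L)$-valued map also extends as a $G$-valued map. Being proper, the morphism is finite, and the lemma follows.
\end{proof}

\subsection{Localization and Riemann--Roch}

Let $Z$ be a separated Deligne--Mumford stack of finite type with a $\CC^*$-action and an equivariant perfect obstruction theory. Let $\iota:F\to Z$ be the fixed locus, and suppose that its virtual normal bundle $N^{\vir}$ has a global resolution. The virtual localization formula \cite{GP,CKL} states that, after inverting $z$,
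\begin{equation}\label{e:loc}
[Z]^{\vir}=\iota_*\frac{[F]^{\vir}}{e(N^{\vir})}.
\end{equation}

Let $F$ be a quasi-projective scheme with a perfect obstruction theory admitting a global resolution, and let $f:F\to X$ be a proper morphism to a smooth variety. The virtual Riemann--Roch formula \cite[Section 3]{FG} states that for $a\in K^0(F)$,
\begin{equation}\label{e:RR}
\td(X)\,\ch f_*\big(a\otimes\cO_F^{\vir}\big)=f_*\big(\ch(a)\td(T^{\vir}_F)\cap[F]^{\vir}\big).
\end{equation}
Here $\cO_F^{\vir}$ lies in the Grothendieck group of coherent sheaves on $F$, with integer coefficients.

\end{document}
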